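\documentclass[preprint,11pt]{elsarticle}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\des}{\operatorname{des}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks[4]
\begin{document}

\begin{frontmatter}
\title{Log-concavity of labeled and marked order polynomials in the binomial basis}
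\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a labeled poset $(P,\omega)$, let $A_{P,\omega}(x)$ count its linear extensions by descents.
We prove that $A_{P,\omega}(1+x)$ is always log-concave with no internal zeros.
Equivalently, every labeled order polynomial has log-concave coefficients in the binomial basis, as the disproved Neggers--Stanley conjecture would have implied.
We prove the latter statement more generally when each element of $P$ is confined to its own interval.
Applications include the face numbers and interior face numbers of unimodular triangulations of order polytopes, and the log-concavity of $A_{P,\omega}(x)$ after a long disjoint chain is added to $P$.
\end{abstract}
\end{frontmatter}

\section{Introduction}
Let $p\in\R[t]$ be a polynomial of degree $d$. Define $\W(p)$ and $\E(p)$ by
\begin{equation*}
\sum_{m\ge0}p(m)x^m=\frac{\W(p)(x)}{(1-x)^{d+1}},\qquad
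p(t)=\sum_{k=0}^d e_k\binom tk,\qquad \E(p)(x)=\sum_{k=0}^d e_kx^k.
\end{equation*}
They are related by
\begin{equation}\label{eq:EW}
\E(p)(x)=(1+x)^d\,\W(p)\Bigl(\frac{x}{1+x}\Bigr).
\end{equation}

Much of the interest in these two transforms comes from posets.
Let $P$ be a poset with $n\ge1$ elements and let $\omega:P\to\{1,\ldots,n\}$ be a bijection.
A \emph{$(P,\omega)$-partition} is a map $f:P\to\R$ such that $a<b$ implies $f(a)\le f(b)$, with strict inequality if $\omega(a)>\omega(b)$.
The \emph{order polynomial} $\Omega_{P,\omega}(t)$ counts those with values in $\{1,\ldots,t\}$.
Then $\W(\Omega_{P,\omega})=xA_{P,\omega}(x)$, where $A_{P,\omega}(x)=\sum_\pi x^{\des(\pi)}$ is summed over the linear extensions of $P$, read as words in the labels.
The coefficients of $\E(\Omega_{P,\omega})$ count the surjective $(P,\omega)$-partitions~\cite[Chapter 3]{Sta12}.

\begin{definition}
We call a sequence $(w_i)$ of nonnegative numbers \emph{LC-NIZ} (log-concave with no internal zeros) if $w_i^2\ge w_{i-1}w_{i+1}$ for all $i$ and its positive terms are consecutive.
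We apply the same term to the polynomial $\sum_i w_ix^i$.
\end{definition}

Neggers~\cite{Neg78}, for order-preserving $\omega$, and Stanley, for all $\omega$, conjectured that $\W(\Omega_{P,\omega})$ and $\E(\Omega_{P,\omega})$ have only real zeros; see~\cite{Bre89}.
Br\"and\'en~\cite{Bra04} and Stembridge~\cite{Ste07} found counterexamples, which leave open whether the two polynomials are LC-NIZ.
A disjoint union of posets corresponds to a Hadamard product of generating functions.
The preservation theorems of Wagner~\cite{Wag92}, of Br\"and\'en, Ferroni, and Jochemko~\cite{BFJ24}, and of Liu and Mao~\cite{LM26} therefore reduce such questions about $\W$ to connected posets.

For graded and sign-graded posets, $A_{P,\omega}$ is known to be unimodal~\cite{RW05,Bra04b}.
For arbitrary posets, the values of the order polynomial are log-concave~\cite{DDP84,Bre89}, and Leake and Mohammadi Yekta~\cite{LY26} recently extended this to unimodular polytopes.
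Bj\"orner and Farley~\cite{BF05} proved that, for order-preserving $\omega$, the coefficients of $\E(\Omega_{P,\omega})$ increase on the first half of their range and decrease on the last quarter.

We settle the question for $\E$, for every labeling and with arbitrary interval constraints.
Give each $a\in P$ a bounded real interval $I_a$ with integer endpoints, each of which may be included or excluded.
For an integer $t\ge0$, put
\begin{equation*}
Z_t=\Z\cup\Bigl\{\frac1{t+1},\ldots,\frac t{t+1}\Bigr\},
\end{equation*}
and let $\Omega_{P,\omega,I}(t)$ be the number of $(P,\omega)$-partitions $f:P\to Z_t$ with $f(a)\in I_a$ for all $a$.
We call it a \emph{marked order polynomial}.
It is $\Omega_{P,\omega}(t)$ when every $I_a=(0,1)$, and $\Omega_{P,\omega}(t+1)$ when every $I_a=[0,1)$.

\begin{theorem}\label{thm:main}
For every labeled poset $(P,\omega)$ and every family of intervals $I$, the polynomial $\E(\Omega_{P,\omega,I})$ is LC-NIZ.
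In particular, $A_{P,\omega}(1+x)$ is LC-NIZ.
\end{theorem}

Theorem~\ref{thm:main} implies both the log-concavity of the values of $\Omega_{P,\omega}$ and Stanley's inequality for linear extensions~\cite{Sta81}.
It does not imply that $A_{P,\omega}(x)$ itself is log-concave, and that question remains open.

Section~\ref{sec:prelim} introduces a multivariate counting function and proves that its differences are nonnegative.
Section~\ref{sec:class} defines a class of functions by a quadratic inequality and shows that the class is closed under summation.
In Section~\ref{sec:proof} we give a criterion for a finite difference to lie in the class and deduce Theorem~\ref{thm:main}.
Section~\ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prelim}
A nonnegative sequence is LC-NIZ exactly when $w_{i-1}w_{j+1}\le w_iw_j$ for all $i\le j$, so the property passes to termwise limits.
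It is also preserved by products of polynomials~\cite{Hog74}.
We set $\E(0)=0$.

\begin{lemma}\label{lem:coefficients}
We have $\Omega_{P,\omega,I}(t)=\sum_k e_k\binom tk$, where $e_k$ is the number of maps counted by $\Omega_{P,\omega,I}(k)$ that take all $k$ noninteger values.
If every $I_a=(0,1)$, then
\begin{equation}\label{eq:ascents}
\sum_k e_kx^{n-k}=\sum_\pi(1+x)^{n-1-\des(\pi)}.
\end{equation}
\end{lemma}

\begin{proof}
Each $I_a$ either contains $(0,1)$ or misses it.
Sorting the maps by the set of noninteger values that they take gives the first formula.
For the second, list the fibers of a surjection in increasing order, and list each fiber by increasing labels.
This is a bijection onto the linear extensions with $k-1$ cuts, such that every descent is cut.
The $n-k$ uncut positions form an arbitrary set of ascents.
\end{proof}

We need the following discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec~\cite{KL19}; see also~\cite{HKS21}.
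Floors and ceilings are taken coordinatewise.

\begin{lemma}\label{lem:KL}
Suppose that $g_1,g_2,g_3,g_4:\Z^r\to[0,\infty)$ satisfy
\begin{equation*}
g_1(x)\,g_2(y)\le g_3\bigl(\lfloor (x+y)/2\rfloor\bigr)\,g_4\bigl(\lceil (x+y)/2\rceil\bigr)\qquad(x,y\in\Z^r).
\end{equation*}
Then $(\sum g_1)(\sum g_2)\le(\sum g_3)(\sum g_4)$.
\end{lemma}

Call a function $F$ \emph{midpoint log-concave} if this hypothesis holds with all $g_i=F$.
This is the multiplicative form of $\mathrm L^\natural$-concavity~\cite{Mur03}.
By Lemma~\ref{lem:KL}, it is preserved by summing out some of the variables.

Let $\N=\{0,1,\ldots\}$ and let $V$ be a nonempty finite set.
For $S\subseteq V$, let $\one_S$ be its indicator vector, and write $\one=\one_V$.
On functions $F:\N^V\to\R$ we use the commuting operators
\begin{equation*}
T_SF(y)=F(y+\one_S),\qquad T_a=T_{\{a\}},\qquad \partial_a=T_a-1,\qquad \Delta=T_V-1.
\end{equation*}

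A \emph{system} consists of a labeled poset $P$, possibly empty, an order ideal $P^-$, integers $u_a\ge-1$ for $a\in P$, and integers $\ell_a\ge0$ for $a\notin P^-$.
A $(P,\omega)$-partition $f:P\to\Z$ is \emph{feasible} if $f(a)\le u_a$ for all $a$ and $f(a)\ge\ell_a$ for $a\notin P^-$.
Fix $\rho>1$ and put $V=P^-\cup\{o\}$, where $o$ is a new symbol.
For $y\in\N^V$ define
\begin{equation}\label{eq:K}
K_P(y)=\rho^{y_o}\cdot\#\{f\text{ feasible}: f(a)\ge-y_a\text{ for all }a\in P^-\}.
\end{equation}
For $0<\eps<1/\rho$, let
\begin{equation*}
C_\eps=\prod_{a\in V}\sum_{j\ge0}\eps^jT_a^j.
\end{equation*}
The count in~\eqref{eq:K} grows at most polynomially.
Hence $C_\eps\Delta^kK_P$ is defined, and it tends to $\Delta^kK_P$ pointwise as $\eps\to0$.
The parameters $\rho$ and $\eps$ serve only to make the following inequalities strict.

\begin{proposition}\label{prop:positive}
Suppose that $K_P$ is not identically zero.
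Then $C_\eps K_P$ is midpoint log-concave, and
\begin{equation*}
\Bigl(\prod_{a\in A}\partial_a\Bigr)\Delta^kC_\eps K_P>0\qquad\text{for all }A\subseteq V,\ k\ge0.
\end{equation*}
\end{proposition}

\begin{proof}
The value $C_\eps K_P(y)$ is the sum of $\rho^{z_o}\prod_a\eps^{z_a-y_a}$ over all $z\ge y$ and all feasible $f$ with $-f(a)\le z_a$ on $P^-$.
In the variables $(y,z,-f)$, each constraint bounds one coordinate, or a difference of two coordinates, by an integer.
Such constraints are inherited by both rounded midpoints, and the weight is log-linear.
So Lemma~\ref{lem:KL} gives the first assertion.

For $x\in\N^{P^-}$ and $m\in\N$, let $n_x(m)$ count the feasible $f$ with $\max(0,-f(a)-m)=x_a$ for all $a\in P^-$.
Write $y=(y_o,y')$. Then
\begin{equation*}
K_P(y+m\one)=\rho^{y_o}\sum_{x\le y'}\rho^mn_x(m).
\end{equation*}
Deleting the unused values among $-m,\ldots,-1$ affects none of the constraints.
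Thus $n_x(m)=\sum_in_{x,i}\binom mi$ with $n_{x,i}\ge0$. Since
\begin{equation}\label{eq:rho}
\rho^m\binom mi=\sum_{k\ge i}\binom ki\rho^i(\rho-1)^{k-i}\binom mk,
\end{equation}
we obtain
\begin{equation*}
\Delta^kK_P(y)=\rho^{y_o}\sum_{x\le y'}c_k(x),\qquad c_k(x)\ge(\rho-1)^kn_x(0)\ge0.
\end{equation*}
Therefore $(\prod_{a\in A}\partial_a)\Delta^kK_P$ is nonnegative.
It is positive at $y$ whenever $n_x(0)>0$ for $x=y'+\one_{A\cap P^-}$.
Subtracting a large constant on $P^-$ from a feasible map produces such $x$ with all coordinates arbitrarily large.
Applying $C_\eps$ thus gives a strictly positive function.
\end{proof}

\section{A class of functions arising from Lov\'asz extensions}\label{sec:class}
An operator $U=\sum_{S}p_ST_S$ is \emph{admissible} if $S$ runs over a chain of subsets of $V$ and $p_S\ge0$ for $S\ne\emptyset,V$.
The coefficients $p_\emptyset$ and $p_V$ may have either sign.

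Given $\xi\in\R^V$, list $V$ as $a_1,\ldots,a_r$ with $\xi_{a_1}\ge\cdots\ge\xi_{a_r}$, and put $S_i=\{a_1,\ldots,a_i\}$. Define
\begin{equation}\label{eq:L}
\delta_{a_i}=T_{S_{i-1}}\partial_{a_i},\qquad
L_\xi=\sum_{a\in V}\xi_a\delta_a=\xi_{a_r}T_V+\sum_{i<r}(\xi_{a_i}-\xi_{a_{i+1}})T_{S_i}-\xi_{a_1}.
\end{equation}
Then $\sum_a\delta_a=\Delta$.
The operator $L_\xi$ is the Lov\'asz extension~\cite{Lov83} of $S\mapsto T_S-1$, and it does not depend on how ties are broken.
The admissible operators are exactly the operators $L_\xi-\lambda$ with $\xi\in\R^V$ and $\lambda\in\R$.

\begin{definition}
Let $\G_V$ be the closure, under pointwise limits, of the set of strictly positive functions $F$ on $\N^V$ such that
\begin{equation}\label{eq:star}
F(y)\,U^2F(y)\le\bigl(UF(y)\bigr)^2
\end{equation}
for every $y\in\N^V$ and every admissible $U$.
\end{definition}

Every member of $\G_V$ satisfies~\eqref{eq:star}.
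Adding a constant to $U$ does not change the difference of the two sides.
So, for positive $F$, the condition says that $UF(y)=0$ implies $U^2F(y)\le0$.

\begin{lemma}\label{lem:base}
A strictly positive midpoint log-concave function on $\N^V$ belongs to $\G_V$.
\end{lemma}

\begin{proof}
Let $U=\sum_{i=0}^rp_iT_{S_i}$, where $\emptyset=S_0\subset\cdots\subset S_r=V$. Put
\begin{equation*}
F_i=F(y+\one_{S_i}),\qquad F_{ij}=F(y+\one_{S_i}+\one_{S_j}),\qquad m_{ij}=1-\frac{F_0F_{ij}}{F_iF_j}.
\end{equation*}
For $i\le j$, midpoint log-concavity gives $F_{ij}F_r\le F_jF_{ir}$ and $F_iF_{jr}\le F_jF_{ir}$.
That is, $m_{ij}\ge m_{ir}$ and $m_{jr}\ge m_{ir}\ge m_{0r}=0$.
Hence $m_{ij}\ge\min(m_{ir},m_{jr})$, with equality if $i$ or $j$ lies in $\{0,r\}$.
With $q_i=p_iF_i$ we get
\begin{equation*}
(UF(y))^2-F(y)\,U^2F(y)=\sum_{i,j}q_iq_jm_{ij}
\ge\int_0^\infty\Bigl(\sum_{i:\,m_{ir}>s}q_i\Bigr)^2ds\ge0.\qedhere
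\end{equation*}
\end{proof}

A \emph{min-map} is a map $\phi:\N^V\to\N^{V'}$ each of whose coordinates is a minimum of finitely many terms $y_a+c$, with $a\in V$ and $c\in\N$.
It is a \emph{substitution} if each minimum has only one term.

\begin{lemma}\label{lem:operations}
\leavevmode
\begin{enumerate}
\item[{\rm(a)}] If $F\in\G_{V'}$ and $\phi$ is a substitution, then $F\circ\phi\in\G_V$. The same holds for every min-map if $F$ is strictly positive and nondecreasing.
\item[{\rm(b)}] The class $\G_V$ is closed under multiplication by $q^{y_a}$, where $q>0$, and by the indicator of an inequality $y_a-y_b\le c$, where $c\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking limits we may assume $F>0$. Fix $y$ and an admissible $U=\sum p_ST_S$.

(a) We have $\phi(y+\one_S)=\phi(y)+\one_{\tau(S)}$, where $\tau(S)$ is the set of coordinates of $\phi$ in which every term attaining the minimum at $y$ has $a\in S$.
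The map $\tau$ is monotone, with $\tau(\emptyset)=\emptyset$ and $\tau(V)=V'$.
So $U'=\sum p_ST_{\tau(S)}$ is admissible. For $S\subseteq S'$,
\begin{equation*}
\phi(y+\one_S+\one_{S'})\le\phi(y)+\one_{\tau(S)}+\one_{\tau(S')}.
\end{equation*}
Equality holds for substitutions, and also whenever $S=\emptyset$ or $S'=V$.
Hence $U(F\circ\phi)(y)=U'F(\phi(y))$ and $U^2(F\circ\phi)(y)\le U'^2F(\phi(y))$.

(b) Let $g(y)$ be $q^{y_a}$ or $\eta^{\max(0,\,y_a-y_b-c)}$, with $0<\eta<1$.
For $S\subseteq S'$, the vectors $\one_S$ and $\one_{S'}$ cannot move $y_a-y_b$ in opposite directions. Therefore
\begin{equation*}
g(y)\,g(y+\one_S+\one_{S'})\le g(y+\one_S)\,g(y+\one_{S'}),
\end{equation*}
with equality if $S=\emptyset$ or $S'=V$.
So~\eqref{eq:star} for $gF$ follows from~\eqref{eq:star} for $F$ and the operator $\sum p_Sg(y+\one_S)T_S$.
Letting $\eta\to0$ gives the indicator.
\end{proof}

The next proposition is an analogue of Pr\'ekopa's theorem for $\G_V$.
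Its proof adapts the classical idea of cutting a body into thin slices, each of which satisfies the same linear constraint as the whole.

\begin{proposition}\label{prop:sum}
Let $F\in\G_{V\cup\{s\}}$, where $s\notin V$. Let $a\in V$ and let $M\ge1$ be an integer. Then
\begin{equation*}
G(y)=\sum_{j=0}^{M-1}F(y,y_a+j)
\end{equation*}
belongs to $\G_V$.
\end{proposition}

\begin{proof}
We may assume $F>0$.
Fix $y$ and $U=L_\xi-\lambda$ with $UG(y)=0$.
We must show that $U^2G(y)\le0$.

For real $r$ and $\beta$, put $S(r)=\{b\in V:\xi_b>r\}$ and
\begin{equation*}
A_\beta=\beta T_V+\int_{-\infty}^\beta\bigl(T_{S(r)}-T_V\bigr)\,dr.
\end{equation*}
Up to a multiple of $T_V$, this is a nonnegative combination of the $T_{S(r)}$ with $r<\beta$.
By~\eqref{eq:L}, up to a constant, $U-A_\beta$ is a nonnegative combination of the $T_{S(r)}$ with $r>\beta$.
Moreover, $A_{\xi_a}$ is the sum of the terms of $U$ whose sets contain $a$.

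For $j\in\N$, let $F_j$ be the function on $\N^V$ obtained from $F$ by freezing the last coordinate at the fixed number $y_a+j$.
For $x=j+\theta$ with $0\le\theta\le1$, put
\begin{equation*}
F_x=(1-\theta)F_j+\theta F_{j+1},\qquad \Phi_x=F_0+\cdots+F_{j-1}+\theta F_j.
\end{equation*}
From now on all functions are evaluated at $y$ after the operators are applied. Define
\begin{align*}
B(x,\beta)&=U\Phi_x+A_\beta F_x,\\
E(x,\beta)&=U^2\Phi_x+2UA_\beta F_x+A_\beta^2(F_{x+1}-F_x).
\end{align*}
At points whose $a$-coordinate is $y_a+i$, the function $G$ agrees with $\Phi_{M+i}-\Phi_i$.
Using this for $i=0,1,2$ gives
\begin{equation}\label{eq:ends}
UG=B(M,\xi_a)-B(0,\xi_a),\qquad U^2G=E(M,\xi_a)-E(0,\xi_a).
\end{equation}
As a function of $\beta$, $B$ is piecewise linear with finitely many slopes $T_{S(\beta)}F_x>0$.
Hence the equation $B(x,\beta(x))=B(0,\xi_a)$ defines a continuous function $\beta(x)$ on $[0,M]$, and $\beta(0)=\beta(M)=\xi_a$.
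By~\eqref{eq:ends}, it is enough to prove that
\begin{equation}\label{eq:slice}
E(j+1,\beta(j+1))\le E(j,\beta(j))\qquad(0\le j<M).
\end{equation}
With the convention $T_sF_j=F_{j+1}$, and writing $A=A_\beta$, we have
\begin{equation}\label{eq:BE}
\begin{aligned}
B(j+\theta,\beta)&=U\Phi_j+\bigl(A+\theta(U+A\partial_s)\bigr)F_j,\\
E(j+\theta,\beta)&=U^2\Phi_j+\bigl(2UA+A^2\partial_s+\theta(U+A\partial_s)^2\bigr)F_j.
\end{aligned}
\end{equation}

Suppose first that $\beta(j+1)\le\beta(j)$.
Put $X=A_{\beta(j)}$, $Y=A_{\beta(j+1)}$ and $U'=(U-X)+YT_s$.
The operator $U'$ is admissible on $V\cup\{s\}$, and $U'F_j=0$ because $B(x,\beta(x))$ is constant.
By~\eqref{eq:BE},
\begin{equation*}
E(j+1,\beta(j+1))-E(j,\beta(j))=U'^2F_j-(X-Y)^2T_sF_j.
\end{equation*}
The first term is nonpositive by~\eqref{eq:star}, and $X-Y$ has nonnegative coefficients.
This gives~\eqref{eq:slice}.

Now suppose that $\beta(j+1)>\beta(j)$.
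Since $B$ is affine in $\theta$, the function $\beta$ would be constant on $[j,j+1]$ if it took some value twice there.
It is therefore strictly increasing on this interval.
It is also smooth, except at the finitely many points where it equals a coordinate of $\xi$.
At any other point $x=j+\theta$, put $S=S(\beta(x))$, $A=A_{\beta(x)}$, and
\begin{equation*}
D=\beta'(x)\bigl((1-\theta)T_S+\theta T_ST_s\bigr),\qquad U'=(U-A)+AT_s+D.
\end{equation*}
Again $U'$ is admissible.
Differentiating~\eqref{eq:BE} along the curve $\beta(x)$ gives $U'F_j=0$ and
\begin{equation*}
\frac{d}{dx}E(x,\beta(x))=\bigl((U+A\partial_s)^2+2D(U+A\partial_s)\bigr)F_j=U'^2F_j-D^2F_j\le0.
\end{equation*}
So~\eqref{eq:slice} holds in this case too.
\end{proof}

\begin{corollary}\label{cor:average}
Let $F\in\G_V$.
\begin{enumerate}
\item[{\rm(a)}] If the series $C_\eps F$ converges pointwise, then $C_\eps F\in\G_V$.
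\item[{\rm(b)}] Let $B_1,\ldots,B_r$ be disjoint nonempty subsets of $V$, and let $0\le\theta_i\le1$. Then the function $\prod_i(1-\theta_i+\theta_iT_{B_i})F$ satisfies~\eqref{eq:star} for every $U=L_\xi-\lambda$ such that $\xi$ is constant on each $B_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Substitute a new variable $y_s$ for $y_a$ in $F$, multiply by $q^{y_s-y_a}$, and apply Proposition~\ref{prop:sum}.
This shows that $\sum_{j<M}q^jT_a^jF\in\G_V$ for all $q>0$.
Part (a) follows by taking limits.
Taking $M=2$ shows that $1-\theta+\theta T_a$ preserves $\G_V$.

For (b), add singletons with $\theta_i=0$ so that the $B_i$ partition $V$, and fix $y$.
The function $z\mapsto F(y+\sum_iz_i\one_{B_i})$ lies in the class by Lemma~\ref{lem:operations}(a).
On this function, $T_{B_i}$ acts as the shift of a single variable, and $U$ acts as an admissible operator.
Now apply the previous paragraph and evaluate at $z=0$.
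\end{proof}

\begin{corollary}\label{cor:glue}
Let $D$ be a finite set disjoint from $V$, and let $a\in V$.
Let $\chi(y,z)$, for $(y,z)\in\N^V\times\N^D$, be the indicator of finitely many integer bounds on differences of two coordinates.
Assume that each $y$ admits only finitely many solutions $z$, and that these satisfy $z_c\ge y_a$ for all $c\in D$.
For a min-map $\phi:\N^{V\cup D}\to\N^{V'}$, put
\begin{equation*}
\Lambda H(y)=\sum_z\chi(y,z)\,H(\phi(y,z)).
\end{equation*}
Then $\Delta\Lambda H=\Lambda\Delta H$.
If $H$ is a limit of strictly positive nondecreasing members of $\G_{V'}$, then $\Lambda H\in\G_V$.
\end{corollary}

\begin{proof}
The map $z\mapsto z+\one$ is a bijection from the solutions for $y$ to those for $y+\one$, and $\phi(y+\one,z+\one)=\phi(y,z)+\one$.
This proves the first claim.
Under the hypothesis on $H$, Lemma~\ref{lem:operations} gives $\chi\cdot(H\circ\phi)\in\G_{V\cup D}$.
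Sum each $z_c$ over $y_a,\ldots,y_a+M-1$ using Proposition~\ref{prop:sum}, and let $M\to\infty$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
The main step passes from the partial differences $\partial_aF$ to $\Delta F$.
It is modeled on the Bochner method of Shenfeld and van Handel~\cite{SvH19}, a relative of which was applied to linear extensions by Chan and Pak~\cite{CP24}.
Here the relevant form is only piecewise quadratic, so an extremal vector with equal coordinates need not satisfy an eigenvalue equation.
The following lemma restores that equation by breaking ties at random.

\begin{lemma}\label{lem:ties}
Let $B$ be a nonempty finite set, and let $g\ge0$ be a function on its subsets with $g(\emptyset)=g(B)=0$.
There is a random ordering of $B$ such that, for each $a\in B$, the set $X_a$ of elements preceding $a$ has the following properties.
\begin{enumerate}
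\item[{\rm(a)}] It is the union of independently selected members of a fixed family of disjoint sets.
\item[{\rm(b)}] The expectation of $g(X_a\cup\{a\})-g(X_a)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|B|$, the case $|B|=1$ being clear.
Let $B_1$ minimize $g$ among the nonempty proper subsets of $B$, and let $B_2=B\setminus B_1$.
Choose $\theta\in[0,1]$ with $(1-\theta)g(B_1)=\theta g(B_2)$, and define
\begin{align*}
g_1(A)&=(1-\theta)g(A)+\theta\bigl(g(B_2\cup A)-g(B_2)\bigr)&&(A\subseteq B_1),\\
g_2(A)&=\theta g(A)+(1-\theta)\bigl(g(B_1\cup A)-g(B_1)\bigr)&&(A\subseteq B_2).
\end{align*}
Each $g_i$ vanishes at $\emptyset$ and at $B_i$.
We have $g(A)\ge g(B_1)$ for nonempty $A\subseteq B_1$, and $g(B_1\cup A)\ge g(B_1)$ for $A\subsetneq B_2$.
Hence $g_1,g_2\ge0$.
Order each $B_i$ by applying the induction hypothesis to $g_i$.
Independently, put $B_2$ before $B_1$ with probability $\theta$, and after it otherwise.
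Then (a) holds, and for $a\in B_i$ the expectation in (b) equals the corresponding one for $g_i$.
\end{proof}

\begin{lemma}\label{lem:difference}
Let $F:\N^V\to\R$. Assume that
\begin{enumerate}
\item[{\rm(C1)}] $\partial_aF\in\G_V$ for every $a\in V$,
\item[{\rm(C2)}] $\partial_a\Delta^jF>0$ for every $a\in V$ and $j=0,1,2$,
\item[{\rm(C3)}] $\partial_a\partial_b\Delta F>0$ for all distinct $a,b\in V$.
\end{enumerate}
Then $\Delta F\in\G_V$.
\end{lemma}

\begin{proof}
Put $G=\Delta F$. By (C2), both $G$ and $\Delta G$ are positive.
Fix $y$, and evaluate everything there.
In the notation of~\eqref{eq:L}, define
\begin{equation*}
Q(\xi)=L_\xi^2G-\frac{(L_\xi G)^2}{G},\qquad N(\xi)=\sum_{a\in V}\xi_a^2\,\delta_a\Delta G.
\end{equation*}
We must show that $Q\le0$.
Neither function depends on how ties are broken, so both are continuous.
They are positively homogeneous of degree two, and $N(\xi)>0$ for $\xi\ne0$ by (C2).
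Hence $Q/N$ has a maximum $\mu$. Since $\Delta=\sum_b\delta_b$,
\begin{equation*}
N(\xi)-Q(\xi)=\frac12\sum_{a\ne b}(\xi_a-\xi_b)^2\,\delta_a\delta_bG+\frac{(L_\xi G)^2}{G}.
\end{equation*}
The sum is positive for nonconstant $\xi$ by (C3), and the last term is positive for constant $\xi\ne0$.
Thus $\mu<1$.

Let $\xi$ attain the maximum, and choose $U=L_\xi-\lambda$ with $UG=0$. Then $U^2G=Q(\xi)$.
Let $B=\{a:\xi_a=c\}$ be a level set of $\xi$, and let $R=\{a:\xi_a>c\}$.
For $A\subseteq B$ and small $t\ge0$,
\begin{align*}
L_{\xi+t\one_A}&=L_\xi+t\,T_R(T_A-1),\\
N(\xi+t\one_A)&=N(\xi)+(2ct+t^2)\,T_R(T_A-1)\Delta G.
\end{align*}
The function $\mu N-Q$ is nonnegative and vanishes at $\xi$.
Differentiating at $t=0$ gives
\begin{equation*}
g(A):=T_R(T_A-1)(\mu c\Delta-U)G\ge0.
\end{equation*}
For $A=B$ the formulas hold for small negative $t$ as well, so $g(B)=0$.

Apply Lemma~\ref{lem:ties} to each level set. For $a\in B$, put
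\begin{equation*}
F_a=\mathbb E[T_{X_a}]\,T_R\partial_aF,\qquad U_a=U-\mu\xi_a\Delta.
\end{equation*}
Telescoping along each ordering gives $\sum_{a\in B}F_a=T_R(T_B-1)F$. Consequently,
\begin{equation}\label{eq:pieces}
\sum_{a\in V}F_a=G,\qquad \sum_{a\in V}\xi_a^2\,\Delta^2F_a=N(\xi),\qquad U_a\Delta F_a=0,
\end{equation}
where the last equation, at the point $y$, is Lemma~\ref{lem:ties}(b).

By (C2), the numbers $F_a$, $\Delta F_a$ and $\Delta^2F_a$ are positive.
Choose $\alpha\in\R$ with $(U_a+\alpha\Delta)F_a=0$.
This operator is $L_{\xi'}-\lambda$, where $\xi'-\xi$ is constant, so $\xi'$ is constant on $B$.
By (C1), Lemma~\ref{lem:ties}(a) and Corollary~\ref{cor:average}(b), inequality~\eqref{eq:star} applies to this operator and to $F_a$.
With~\eqref{eq:pieces}, it gives
\begin{equation*}
0\ge(U_a+\alpha\Delta)^2F_a=U_a^2F_a+\alpha^2\Delta^2F_a\ge U_a^2F_a.
\end{equation*}
Therefore
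\begin{equation*}
U^2F_a=U_a^2F_a+\mu^2\xi_a^2\,\Delta^2F_a\le\mu^2\xi_a^2\,\Delta^2F_a.
\end{equation*}
Summing over $a$ yields $\mu N(\xi)\le\mu^2N(\xi)$.
Since $\mu<1$, this forces $\mu\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show, by induction on $k$, that
\begin{equation}\label{eq:claim}
\Delta^kK_P\in\G_V\quad\text{for every system }P.
\end{equation}
We may assume $K_P\not\equiv0$, since $0\in\G_V$.
For $k=0$, combine Proposition~\ref{prop:positive} with Lemma~\ref{lem:base} and let $\eps\to0$.

Assume~\eqref{eq:claim} for some $k$.
By Corollary~\ref{cor:average}(a) and Proposition~\ref{prop:positive}, the function
\begin{equation*}
F=C_\eps\Delta^kK_P
\end{equation*}
is a strictly positive nondecreasing member of $\G_V$.
In particular, for every system, $\Delta^kK_P$ may serve as $H$ in Corollary~\ref{cor:glue}.
We check that $F$ satisfies the hypotheses of Lemma~\ref{lem:difference}.

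\medskip
\noindent\textbf{Condition (C1).}
We have $\partial_oF=(\rho-1)F\in\G_V$.
Let $a\in P^-$ and $D=\{c:c\le a\}$.
The poset $P\setminus D$ is a system, with ideal $P^-\setminus D$ and the same bounds.
For $c<b$, put $\sigma(c,b)=1$ if $\omega(c)>\omega(b)$, and $\sigma(c,b)=0$ otherwise.

Apart from the factor $\rho^{y_o}$, the number $\partial_aK_P(y)$ counts the feasible $f$ with $f(a)=-y_a-1$ and $f(b)\ge-y_b$ for the other $b\in P^-$.
Write $f(c)=-z_c-1$ for $c\in D$.
The conditions on $z\in\N^D$ are
\begin{equation*}
z_a=y_a,\qquad z_c\le y_c-1\quad(c<a),\qquad z_{b}\le z_c-\sigma(c,b)\quad(c<b\le a).
\end{equation*}
They imply $z_c\ge y_a$ for all $c\in D$. Let $\chi(y,z)$ be their indicator.
Since $f$ is negative on $D$, the upper bounds on $D$ hold automatically, as do the relations between $D$ and $P\setminus P^-$.
The remaining conditions are that $f$ is feasible on $P\setminus D$ and that $f(b)\ge-\phi_b(y,z)$ for $b\in P^-\setminus D$, where
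\begin{equation}\label{eq:phi}
\phi_b(y,z)=\min\bigl(\{y_b\}\cup\{z_c+1-\sigma(c,b):c\in D,\ c<b\}\bigr).
\end{equation}
Together with $\phi_o=y_o$, this is a min-map, and $\partial_aK_P=\Lambda K_{P\setminus D}$.
Corollary~\ref{cor:glue} gives
\begin{equation*}
\partial_a\Delta^kK_P=\Lambda\Delta^kK_{P\setminus D}\in\G_V.
\end{equation*}
Hence $\partial_aF\in\G_V$ by Corollary~\ref{cor:average}(a).

\medskip
\noindent\textbf{Conditions (C2) and (C3).}
These are the cases $A=\{a\}$ and $A=\{a,b\}$ of Proposition~\ref{prop:positive}.

\medskip
Lemma~\ref{lem:difference} now gives $C_\eps\Delta^{k+1}K_P\in\G_V$.
Letting $\eps\to0$ completes the induction.

Next let $p=\Omega_{P,\omega,I}$, and assume $p\ne0$.
Let $D$ be the ideal generated by the elements $a$ with $I_a\subseteq(-\infty,0]$, and let $P^+$ be the filter generated by those with $I_a\subseteq[1,\infty)$.
These sets are disjoint because $p\ne0$. Put $P^-=P\setminus(D\cup P^+)$.

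Identify $Z_t$ with $\Z$ by the increasing bijection that sends $1$ to $0$.
The noninteger points become $-t,\ldots,-1$.
The interval constraints then take the following form, with all constants independent of $t$:
\begin{itemize}
\item for $c\in D$, we have $f(c)=-z_c-1$, where $z_c-t$ lies in a fixed finite interval of $\N$;
\item for $b\in P^-$, we have $-(t+r_b)\le f(b)\le u_b$, where $r_b\ge0$ and $u_b\ge-1$;
\item for $b\in P^+$, we have $\ell_b\le f(b)\le u_b$, where $0\le\ell_b\le u_b$.
\end{itemize}
Thus $P\setminus D$ is a system, and $\rho^tp(t)=\Lambda K_{P\setminus D}(t)$ for an operator $\Lambda$ as in Corollary~\ref{cor:glue}, with the single free variable $t$.
Here $\chi$ records the constraints within $D$, $\phi_o=t$, and $\phi_b$ is given by~\eqref{eq:phi} with $y_b$ replaced by $t+r_b$.

By~\eqref{eq:claim} and Corollary~\ref{cor:glue}, each function $\Delta^k(\rho^tp(t))$ satisfies~\eqref{eq:star}.
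Let $w_k$ be its value at $t=0$.
Taking $U=\Delta$ gives $w_kw_{k+2}\le w_{k+1}^2$.
By Lemma~\ref{lem:coefficients} and~\eqref{eq:rho},
\begin{equation*}
w_k=\sum_{i\le k}\binom ki\rho^i(\rho-1)^{k-i}e_i,
\end{equation*}
which is positive from the first index with $e_k>0$ onward and zero before it.
So $(w_k)$ is LC-NIZ, and letting $\rho\to1$ shows that $(e_k)$ is LC-NIZ.

Finally, the labeling $n+1-\omega$ exchanges ascents and descents.
For that labeling, the right-hand side of~\eqref{eq:ascents} is $A_{P,\omega}(1+x)$, which is therefore LC-NIZ.
\end{proof}

\begin{remark}
If $\E(p)$ is LC-NIZ, then $p(0),p(1),\ldots$ is log-concave.
Indeed, $p(m)$, $\Delta p(m)$ and $\Delta^2p(m)$ are consecutive coefficients of $(1+x)^m\E(p)(x)$, and
\begin{equation*}
(\Delta p(m))^2-p(m)\,\Delta^2p(m)=p(m+1)^2-p(m)\,p(m+2).
\end{equation*}
Ferroni~\cite{Fer26} constructed smooth polytopes with regular unimodular flag triangulations whose Ehrhart functions are not log-concave.
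So Theorem~\ref{thm:main} does not extend to the Ehrhart polynomials of all such polytopes.
\end{remark}

\section{Applications}\label{sec:app}
The \emph{order polytope} $\mathcal O(P)$ consists of the order-preserving maps $P\to[0,1]$.
Write $\Omega$ and $\overline\Omega$ for the order polynomials of an order-preserving and an order-reversing labeling of $P$.
For $t\ge1$, the dilate $t\mathcal O(P)$ has $\Omega(t+1)$ lattice points, of which $\overline\Omega(t-1)$ are interior~\cite{Sta86}.
Thus $h^*_{\mathcal O(P)}=A_{P,\omega}$ for order-preserving $\omega$.

\begin{corollary}
For every finite poset $P$, the polynomial $h^*_{\mathcal O(P)}(1+x)$ is LC-NIZ.
In every unimodular triangulation of $\mathcal O(P)$, the numbers $f_k$ of $k$-dimensional faces are LC-NIZ, and so are the numbers $f_k^\circ$ of interior $k$-dimensional faces.
\end{corollary}

\begin{proof}
The first assertion is part of Theorem~\ref{thm:main}.
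The relative interior of the $t$-th dilate of a unimodular $k$-simplex contains $\binom{t-1}k$ lattice points.
Hence $\Omega(t+2)=\sum_kf_k\binom tk$ and $\overline\Omega(t)=\sum_kf_k^\circ\binom tk$.
Apply Theorem~\ref{thm:main} with $I_a=[0,1]$ and with $I_a=(0,1)$, respectively.
\end{proof}

A Hadamard product turns Theorem~\ref{thm:main} into a statement about descent polynomials themselves.
Let $\mathbf M$ be a chain of $M$ elements with increasing labels.

\begin{corollary}
For every labeled poset $(P,\omega)$ and all sufficiently large $M$, the descent polynomial of the disjoint union $P\sqcup\mathbf M$ is LC-NIZ.
In particular, the Cartesian product of $\mathcal O(P)$ with a unimodular simplex of sufficiently large dimension has an LC-NIZ $h^*$-polynomial.
\end{corollary}

\begin{proof}
Let $p(t)=\Omega_{P,\omega}(t+1)$ and $q(t)=\binom{t+M}M$, so that the descent polynomial in question is $\W(pq)$.
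Write $\W(p)=\sum_ia_ix^i$ and $\E(p)=\sum_ke_kx^k$.
The product formula of~\cite{FK14}, in the form given in~\cite[Lemma 2.1]{LM26}, and~\eqref{eq:EW} yield
\begin{equation*}
c_k:=[x^k]\W(pq)=\sum_ia_i\binom{n-i}{k-i}\binom{M+i}k,\qquad e_k=\sum_ia_i\binom{n-i}{k-i}.
\end{equation*}
For $M\ge n$ the two sequences have the same support, and $c_k/M^k\to e_k/k!$ as $M\to\infty$.
By Theorem~\ref{thm:main}, the limit sequence is strictly log-concave on this support, which is an interval.
The same therefore holds for $(c_k)$ when $M$ is large.
\end{proof}

\begin{remark}
Stanley's inequality~\cite{Sta81} is a limiting case of Theorem~\ref{thm:main}.
Fix $v\in P$, and let $N_k$ count the linear extensions with exactly $k$ elements before $v$.
Place a chain of $M$ elements above $P$ and take an order-preserving labeling.
Put $I_v=\{1\}$ and $I_a=(0,R]$ for $a\ne v$.
For $0\le k<n$ and $d_k=n+M-1-k$, Lemma~\ref{lem:coefficients} gives $e_k/R^{d_k}\to N_k/d_k!$ as $R\to\infty$.
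So $(N_k/d_k!)$ is LC-NIZ.
Multiplying by $d_0!\,M^{-k}$ and letting $M\to\infty$ gives $N_k^2\ge N_{k-1}N_{k+1}$.
\end{remark}

\end{document}
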